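\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[title]{appendix}
\usepackage[margin=3.3cm]{geometry}

\def\asdim{\operatorname{asdim}}
\def\capdim{\operatorname{capdim}}
\def\vcd{\operatorname{vcd}}
\def\cd{\operatorname{cd}}
\def\Ext{\operatorname{Ext}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathcal T}}
\def\B{{\mathcal B}}
\def\M{{\mathcal M}}
\def\ML{\mathcal{ML}}
\def\EL{\mathcal{EL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{On the dimension of convex cocompact subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the quotient of Teichm\"uller space by a torsion-free convex
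cocompact group is a strongly pseudoconvex manifold. We deduce that such a
group has asymptotic dimension at most $3g-3+p$, where $g$ is the genus of the
surface and $p$ is the number of punctures.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be an orientable surface of genus $g$ with $p$ punctures, and
assume that $\xi=3g-3+p$ is at least $2$. The curve complex
$\mathcal C(\Sigma)$ is hyperbolic \cite{MM}, and its Gromov boundary is the
space $\EL$ of ending laminations \cite{Kla}. Bell and Fujiwara \cite{BF} proved
that $\mathcal C(\Sigma)$ has finite asymptotic dimension. Bestvina and Bromberg
\cite{BB} then showed that $\asdim\mathcal C(\Sigma)$ is at most $4g+p-3$ when
$p>0$, and at most $4g-4$ when $p=0$.

The expected growth rate is $3g$ rather than $4g$. Hensel and Przytycki
\cite{HP} conjectured that $\EL$ is the N\"obeling space of dimension $\xi-1$.
Gabai \cite{Gab} proved this for punctured spheres and showed that
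$\dim\EL\geq\xi-1$ for every surface. The upper bounds of Gabai and of
Bestvina--Bromberg come from counting strata of train tracks, and there are
about $4g$ levels of strata.

In this paper we prove the conjectured upper bound for the subsets of $\EL$ that
are boundaries of groups. Following Farb and Mosher \cite{FM}, a subgroup $H$ of
the mapping class group $MCG(\Sigma)$ is {\it convex cocompact} if its orbits in
Teichm\"uller space $\T$ are quasi-convex. Kent--Leininger \cite{KL} and
Hamenst\"adt \cite{Ham} showed that this holds if and only if $H$ is finitely
generated and its orbit maps to $\mathcal C(\Sigma)$ are quasi-isometric
embeddings. Such a group is hyperbolic, and its boundary $\partial H$ embeds in
$\EL$.

\begin{main}
If $H<MCG(\Sigma)$ is convex cocompact, then
$$\asdim H=\vcd H\leq 3g-3+p.$$
\end{main}

\begin{cor}\label{boundary}
The boundary of a convex cocompact subgroup has covering dimension and capacity
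dimension at most $3g-4+p$.
\end{cor}

Two general bounds were available before. One is the bound of \cite{BB}, which
Cordes and Hume \cite{CH} applied to stable subsets of $MCG(\Sigma)$. The other
is Harer's computation \cite{Har} of $\vcd MCG(\Sigma)$, which for $g\geq2$ is
$4g-5$ if $p=0$ and $4g-4+p$ if $p>0$. The Main Theorem improves on Harer's bound
by $g-2$ for closed surfaces and by $g-1$ for punctured ones.

This falls short of the conjecture. We do not determine $\dim\EL$ or
$\asdim\mathcal C(\Sigma)$, since the proof needs a cocompact group action (see
Remark \ref{limits}). We also do not know for which surfaces the bound in the
Main Theorem is attained.

The number $\xi$ enters the proof as the complex dimension of $\T$. A complex
manifold is {\it strongly pseudoconvex} if it has a continuous exhaustion
function that is strictly plurisubharmonic outside a compact set. By theorems of
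Grauert and Narasimhan, such a manifold differs from a Stein space only along a
compact analytic subset.

\begin{thm}\label{pseudoconvex}
If $H<MCG(\Sigma)$ is torsion-free and convex cocompact, then $\T/H$ is strongly
pseudoconvex. It is Stein if in addition $H^2(H;\R)=0$, for example if $H$ is
free.
\end{thm}

For the trivial group this is the theorem of Bers and Ehrenpreis \cite{BE} that
$\T$ is Stein. Theorem \ref{pseudoconvex} also restricts surface bundles with
hyperbolic fundamental group. A negatively curved closed manifold that fibers
with fiber a closed surface of genus $g$ has dimension at most $3g-1$ (Corollary
\ref{bundles}). A Kodaira fibration whose base curve can be moved in moduli space
never has hyperbolic fundamental group (Corollary \ref{kodaira}).

The model for our argument is a convex cocompact group acting on the complex
ball. There the distance to the convex core is a convex function, and this makes
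the quotient strongly pseudoconvex; see for instance \cite{DK}. That function is
not available here. The Teichm\"uller metric is not nonpositively curved, and
Weil--Petersson curvature is not pinched. The usual plurisubharmonic functions on
$\T$, such as the hyperbolic length of a curve, are unbounded on the orbits of
$H$, so their translates cannot be combined into an invariant function.

We measure lengths in a $3$-manifold instead. Fix a basepoint $o\in\T$ and let
$L_\mu(Y)$ be the length of a measured lamination $\mu$ in the quasi-Fuchsian
manifold with conformal boundary components $o$ and $Y$. The function
$-\log L_\mu$ is plurisubharmonic. It tends to infinity as $Y$ moves in the
direction of $\mu$, and it stays bounded as $Y$ moves towards the limit set of
$H$. The complex analysis of Bers slices has been studied by Shiga \cite{Shi} and
Miyachi \cite{Miy}, among others. What we add is the use of these lengths to build
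an invariant exhaustion. The proof has four steps.
\begin{itemize}
\item (Lemma \ref{directions}) The directions in which one can leave the orbit
  $Ho$ at unit speed form a compact set $F$ of laminations, each of which crosses
  every lamination in the limit set.
\item (Proposition \ref{barrier}) The lengths $L_\mu$, $\mu\in F$, give a
  strictly plurisubharmonic function that is proper on the Dirichlet domain and is
  bounded above near the limit set.
\item (Proposition \ref{exhaustion}) The supremum of its translates, truncated
  from below, is an exhaustion of $\T/H$.
\item (Proposition \ref{morse} and Lemma \ref{exceptional}) Cohomology above
  degree $\xi$ is carried by a compact subvariety. By Diaz's theorem on complete
  subvarieties of moduli space, this subvariety is too small to carry any.
\end{itemize}

{\bf Plan of the paper.} Section 2 fixes notation and constructs $F$. Section 3
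studies lengths on a Bers slice, and Section 4 builds the exhaustion. Section 5
proves the Main Theorem and its consequences. The appendix contains the Morse
theory used in Section 5.

\section{Convex cocompact subgroups}

\subsection{Notation and background}

Teichm\"uller space $\T$ is a contractible complex manifold of dimension $\xi$.
The group $MCG(\Sigma)$ acts on it properly by biholomorphisms, preserving the
Teichm\"uller metric $d$. Torsion-free subgroups act freely, and $MCG(\Sigma)$
has a torsion-free subgroup of finite index.

We identify measured foliations with measured laminations and write $\ML$ for the
space of these. The intersection number is denoted $i(\cdot,\cdot)$. For $Y\in\T$
and $\mu\in\ML$, let $\ell_Y(\mu)$ be the hyperbolic length and $\Ext_Y(\mu)$ the
extremal length. Both are continuous in $(Y,\mu)$. For $X,Y\in\T$ we have
\begin{align}
\Ext_Y(\mu)&\leq e^{2d(X,Y)}\Ext_X(\mu),\label{kerckhoff}\\
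\ell_Y(\mu)^2&\leq 2\pi|\chi(\Sigma)|\Ext_Y(\mu).\label{area}
\end{align}
For \eqref{kerckhoff} see \cite{Ker}. Inequality \eqref{area} follows by using
the hyperbolic metric in the definition of extremal length.

Fix $o\in\T$ and let
$$S=\{\mu\in\ML:\Ext_o(\mu)=1\},$$
a compact set. By the theorems of Teichm\"uller and of Hubbard--Masur \cite{HM},
each $\mu\in S$ determines a unit speed geodesic ray $r_\mu$ starting at $o$ with
\begin{equation}\label{ray}
\Ext_{r_\mu(t)}(\mu)=e^{-2t},
\end{equation}
and $(\mu,t)\mapsto r_\mu(t)$ is a homeomorphism from $S\times(0,\infty)$ to
$\T-\{o\}$. For $Y\neq o$ we write $\mu(Y)\in S$ for the direction of $Y$, so
that $Y=r_{\mu(Y)}(d(o,Y))$.

We will use Masur's criterion \cite{Mas}: if $r_\lambda$ projects into a compact
subset of moduli space, then $\lambda$ is filling and uniquely ergodic. For such a
$\lambda\in S$, the only $\mu\in S$ with $i(\lambda,\mu)=0$ is $\lambda$ itself.

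\subsection{Limit directions and escaping directions}\label{setup}

From now until the end of Section 4, $H$ is an infinite, torsion-free, convex
cocompact subgroup. By definition there is $A>0$ such that every geodesic segment
joining two points of $Ho$ lies in the closed $A$-neighborhood of $Ho$. We define
three sets.
\begin{itemize}
\item $\Lambda\subset S$ is the set of limits of sequences $\mu(h_io)$, where the
  $h_i\in H$ are distinct.
\item $D=\{Y\in\T: d(Y,Ho)=d(Y,o)\}$ is the Dirichlet domain.
\item $F=\{\mu\in S: r_\mu(A+1)\in D\}$.
\end{itemize}
The sets $\Lambda$ and $F$ are compact, and $\Lambda$ is nonempty. Every
$H$-orbit in $\T$ meets $D$.

\begin{lemma}\label{directions}
\begin{enumerate}[(i)]
\item If $Y\in D$ and $d(o,Y)\geq A+1$, then $\mu(Y)\in F$. The set $F$ is
  nonempty.
\item If $\lambda\in\Lambda$ and $\mu\in F$, then $i(\lambda,\mu)>0$.
\end{enumerate}
\end{lemma}

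\begin{proof}
(i) Let $X$ be the point of $[o,Y]$ at distance $A+1$ from $o$. For $h\in H$,
$$d(X,ho)\geq d(Y,ho)-d(X,Y)\geq d(Y,o)-d(X,Y)=d(X,o).$$
Hence $X\in D$, that is, $\mu(Y)\in F$. Moduli space is not compact, so neither
is $\T/H$. Thus $D$ is unbounded and such points $Y$ exist.

(ii) Write $\lambda=\lim\mu(h_io)$ with the $h_i$ distinct. Then
$d(o,h_io)\to\infty$, so the segments $[o,h_io]$ converge to $r_\lambda$. It
follows that $r_\lambda$ stays within distance $A$ of $Ho$. This has two
consequences. First, $r_\lambda(A+1)\notin D$, so $\lambda\neq\mu$. Second,
$r_\lambda$ projects into a compact subset of moduli space. Masur's criterion now
gives $i(\lambda,\mu)>0$.
\end{proof}

\section{Lengths on a Bers slice}

\subsection{The length function}

Let $AH(\Sigma)$ be the space of marked hyperbolic $3$-manifolds homotopy
equivalent to $\Sigma$ in which the peripheral loops are parabolic, with the
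algebraic topology. For $Y\in\T$ let $Q(Y)\in AH(\Sigma)$ be the quasi-Fuchsian
manifold whose conformal boundary consists of $Y$ and the mirror image of $o$. We
need the following facts, due to Bers \cite{Bers}.
\begin{enumerate}[(B1)]
\item The holonomy of $Q(Y)$ depends holomorphically on $Y$, and $Q(o)$ is
  Fuchsian.
\item The closure $\B$ of $Q(\T)$ in $AH(\Sigma)$ is compact.
\item A closed curve $\gamma$ has geodesic length at most $2\ell_Y(\gamma)$ in
  $Q(Y)$.
\item There is a holomorphic embedding $\beta:\T\to\C^\xi$ with bounded image. We
  scale it so that $|\beta|\leq1$.
\end{enumerate}

We also need Thurston's length function. Part (i) below is the main theorem of
\cite{Br1}. Part (ii) rests on the theory of ends of Thurston and Bonahon
\cite{Bon}. A lamination of length zero in $M\in\B$ is supported in the end
invariant of $M$, which is a geodesic lamination; see \cite{Br1,Br2}.

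\begin{thm}\label{length}
\begin{enumerate}[(i)]
\item There is a continuous function $L:AH(\Sigma)\times\ML\to[0,\infty)$ such
  that, for every simple closed curve $\gamma$ and $t\geq 0$, $L(M,t\gamma)$ is $t$
  times the translation length of $\gamma$ in $M$.
\item If $M\in\B$ and $L(M,\lambda)=L(M,\mu)=0$, then $i(\lambda,\mu)=0$.
\end{enumerate}
\end{thm}

We abbreviate $L(Q(Y),\mu)$ to $L_\mu(Y)$.

\begin{lemma}\label{harmonic}
For every nonzero $\mu\in\ML$, the function $L_\mu$ is positive and pluriharmonic
on $\T$. There is a constant $C=C(\Sigma)$ such that
$$L_\mu(Y)\leq C\sqrt{\Ext_Y(\mu)}\qquad\text{for all }Y\in\T.$$
\end{lemma}

\begin{proof}
Let $\gamma$ be an essential nonperipheral simple closed curve. It is loxodromic
in every $Q(Y)$. By (B1), the eigenvalue $a(Y)$ of its holonomy with $|a(Y)|>1$
is locally a holomorphic function of $Y$. Therefore $L_\gamma=2\log|a|$ is
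pluriharmonic.

Weighted simple closed curves are dense in $\ML$. By Theorem \ref{length}(i),
$L_\mu$ is then a locally uniform limit of nonnegative pluriharmonic functions, so
it is nonnegative and pluriharmonic. Since $L_\mu(o)=\ell_o(\mu)>0$, the minimum
principle shows that it is positive everywhere.

By (B3) and continuity we have $L_\mu(Y)\leq2\ell_Y(\mu)$. Now apply
\eqref{area}.
\end{proof}

\subsection{A barrier function}

\begin{definition}
A continuous function $f$ on a complex manifold is {\it strictly
plurisubharmonic} if near each point there are holomorphic coordinates $z$ and an
$\epsilon>0$ such that $f-\epsilon|z|^2$ is plurisubharmonic.
\end{definition}

This property does not depend on the choice of coordinates. It is preserved by
taking the maximum of finitely many functions and by adding a continuous
plurisubharmonic function.

\begin{prop}\label{barrier}
There are a continuous strictly plurisubharmonic function $v:\T\to\R$ and a
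constant $B$ with the following properties.
\begin{enumerate}[(1)]
\item If $Y\in D$ and $d(o,Y)\geq A+1$, then $v(Y)\geq d(o,Y)-B$.
\item For every compact set $K\subset\T$, we have $v\leq B$ on $hK$ for all but
  finitely many $h\in H$.
\end{enumerate}
\end{prop}

It is important that $B$ does not depend on $K$.

\begin{proof}
Define
$$u(Y)=\max_{\mu\in F}\bigl(-\log L_\mu(Y)\bigr),\qquad v=u+|\beta|^2.$$
The function $-\log$ is convex, so by Lemma \ref{harmonic} each $-\log L_\mu$ is
plurisubharmonic. Since $F$ is compact and $L$ is continuous, $u$ is continuous.
A continuous supremum of plurisubharmonic functions is plurisubharmonic. Hence $v$
is strictly plurisubharmonic, and $u\leq v\leq u+1$.

{\bf Proof of (1).} By Lemma \ref{directions}(i), $\mu(Y)\in F$. Lemma
\ref{harmonic} and \eqref{ray} give $L_{\mu(Y)}(Y)\leq Ce^{-d(o,Y)}$. So (1) holds
whenever $B\geq\log C$.

{\bf Proof of (2).} Let
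$$Z=\{M\in\B: L(M,\lambda)=0\text{ for some }\lambda\in\Lambda\}.$$
This set is compact because $\B$ and $\Lambda$ are compact and $L$ is continuous.
By Lemma \ref{directions}(ii) and Theorem \ref{length}(ii), $L$ does not vanish on
$Z\times F$. Choose $b>0$ so that $L>b$ on $Z\times F$, and let
$$U=\{M\in\B: L(M,\mu)>b\text{ for all }\mu\in F\}.$$
Then $U$ is an open neighborhood of $Z$ in $\B$. Neither $b$ nor $U$ depends on
$K$.

{\it Claim.} $Q(hK)\subset U$ for all but finitely many $h\in H$.

Suppose not. Then there are distinct nontrivial $h_i\in H$ and points $Y_i\in K$
with $Q(h_iY_i)\notin U$. Put $\lambda_i=\mu(h_io)$. After passing to a
subsequence, $\lambda_i\to\lambda\in\Lambda$ and, by (B2),
$Q(h_iY_i)\to M\in\B-U$. Since $d(h_iY_i,h_io)=d(Y_i,o)$, \eqref{kerckhoff} and
\eqref{ray} give
$$\Ext_{h_iY_i}(\lambda_i)\leq e^{2d(Y_i,o)}\Ext_{h_io}(\lambda_i)
=e^{2d(Y_i,o)-2d(o,h_io)}.$$
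The distances $d(Y_i,o)$ are bounded and $d(o,h_io)\to\infty$, so the right side
tends to $0$. By Lemma \ref{harmonic}, $L_{\lambda_i}(h_iY_i)\to0$. Continuity of
$L$ gives $L(M,\lambda)=0$, so $M\in Z\subset U$. This contradiction proves the
Claim.

If $Q(Y)\in U$ then $v(Y)\leq1-\log b$. We may therefore take
$B=\max\{\log C,\,1-\log b\}$.
\end{proof}

\section{The exhaustion}

With $v$ and $B$ as in Proposition \ref{barrier}, define
$$\psi(Y)=\max\Bigl\{B,\ \sup_{h\in H}v(hY)\Bigr\}.$$
This function is $H$-invariant, so it descends to $\T/H$.

\begin{prop}\label{exhaustion}
The function $\psi$ is finite and continuous. Its sublevel sets in $\T/H$ are
compact, and it is strictly plurisubharmonic on $\{\psi>B\}$. In particular $\T/H$
is strongly pseudoconvex.
\end{prop}

\begin{proof}
Let $K$ be a compact neighborhood of a point of $\T$. By Proposition
\ref{barrier}(2), there are finitely many elements $h_1,\dots,h_k\in H$ such that
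$$\psi=\max\{B,\ v\circ h_1,\dots,v\circ h_k\}\quad\text{on }K.$$
Thus $\psi$ is finite and continuous. Near a point where $\psi>B$ the constant can
be dropped. The remaining functions are strictly plurisubharmonic because each
$h_j$ is a biholomorphism, and so is their maximum.

Now consider a point of $\T/H$ at which $\psi\leq c$, and represent it by
$Y\in D$. By Proposition \ref{barrier}(1), either $d(o,Y)\leq A+1$ or
$$d(o,Y)-B\leq v(Y)\leq\psi(Y)\leq c.$$
So $\{\psi\leq c\}$ is a closed subset of the image of a closed ball in $\T$, and
is therefore compact. In particular $\psi$ is strictly plurisubharmonic outside
the compact set $\{\psi\leq B\}$.
\end{proof}

\section{Dimension}

\subsection{The exceptional set}

We use the following solution of the Levi problem. The form for continuous
exhaustion functions is due to Narasimhan.

\begin{thm}[Grauert \cite{Gr}, Narasimhan \cite{Nar2}]\label{grauert}
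Let $N$ be a strongly pseudoconvex complex manifold. There are a Stein space $N'$,
a proper holomorphic surjection $\pi:N\to N'$, and a finite set $P\subset N'$,
with the following properties. The map $\pi$ is biholomorphic over $N'-P$, and the
fibers over $P$ are connected and of positive dimension.
\end{thm}

The compact analytic set $E=\pi^{-1}(P)$ is the {\it exceptional set} of $N$.
Holomorphic functions separate the points of $N'$, so $E$ contains every compact
irreducible analytic subset of $N$ of positive dimension. If $E$ is empty then $N$
is Stein. In that case we set $\dim_\C E=0$.

The next statement is a variant of the theorem of Andreotti and Frankel \cite{AF}.
It is standard, but we need it with local coefficients, so a proof is included in
the appendix.

\begin{prop}\label{morse}
Let $N$ be a strongly pseudoconvex manifold of complex dimension $n$ with
exceptional set $E$. For every local system $V$ on $N$,
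$$H^j(N;V)=0\qquad\text{if }j>\max\{n,\,2\dim_\C E\}.$$
\end{prop}

\begin{lemma}\label{exceptional}
Let $H$ be an infinite, torsion-free, convex cocompact subgroup and let $E$ be the
exceptional set of $\T/H$.
\begin{enumerate}[(i)]
\item $2\dim_\C E\leq\xi$.
\item If $E$ has dimension $q\geq 1$, then $H^{2k}(H;\R)\neq0$ for all
  $1\leq k\leq q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map from $\T/H$ to moduli space is holomorphic and has discrete fibers, so
it is finite on the compact set $E$. By Remmert's proper mapping theorem and Chow's
theorem, the image of $E$ is a complete algebraic subvariety of the same dimension.
Ordering the punctures replaces moduli space by a finite branched cover
$\M_{g,p}$. It is therefore enough to bound the dimension of a complete subvariety
$W\subset\M_{g,p}$.

If $g\leq1$, then $\M_{g,p}$ is affine and $\dim W=0$. If $g\geq2$ and $p=0$,
Diaz's theorem \cite{Diaz} states that $\dim W\leq g-2$.

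Suppose that $g\geq2$ and $p\geq1$. The fibers of the forgetful map
$\M_{g,p}\to\M_{g,1}$ are finite quotients of configuration spaces of a punctured
curve, so they are affine. Hence this map is finite on $W$. The fibers of
$\M_{g,1}\to\M_g$ have dimension one, so Diaz's theorem gives $\dim W\leq g-1$.

In all cases $2\dim W\leq 3g-3+p$.

(ii) The Weil--Petersson form descends to a K\"ahler form $\omega$ on $\T/H$. The
integral of $\omega^q$ over a $q$-dimensional component of $E$ is positive. Hence
$[\omega]^k\neq0$ for $k\leq q$. Finally, $\T/H$ is a $K(H,1)$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{pseudoconvex}]
If $H$ is trivial then $\T/H=\T$ is Stein \cite{BE}. Otherwise $H$ is infinite, and
$\T/H$ is strongly pseudoconvex by Proposition \ref{exhaustion}. If $H^2(H;\R)=0$,
then the exceptional set is empty by Lemma \ref{exceptional}(ii), so $\T/H$ is
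Stein.
\end{proof}

\begin{proof}[Proof of the Main Theorem and Corollary \ref{boundary}]
We may assume that $H$ is infinite. Passing to a subgroup of finite index preserves
convex cocompactness and all the invariants in question, so we may also assume that
$H$ is torsion-free.

Then $\T/H$ is a $K(H,1)$. It is strongly pseudoconvex of complex dimension $\xi$.
By Proposition \ref{morse} and Lemma \ref{exceptional}(i), $H^j(H;V)=0$ for every
$H$-module $V$ and every $j>\xi$. Thus $\cd H\leq\xi$.

The group $H$ is hyperbolic \cite{FM}. Bestvina and Mess \cite{BM} proved that
$\cd H=\dim\partial H+1$. Buyalo and Lebedeva \cite{BL} proved that
$\asdim H=\dim\partial H+1$ and that $\capdim\partial H=\dim\partial H$. Both
statements follow.
\end{proof}

\begin{remark}\label{limits}
Cocompactness is essential when we apply Theorem \ref{grauert}, because it makes
the locus where $\psi$ fails to be strictly plurisubharmonic compact. Without a
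group action, pseudoconvexity does not control the dimension of a limit set. For
example, in the complex ball the metric neighborhoods of the convex hull of any
closed subset of the sphere are strictly pseudoconvex, whatever the dimension of
that subset. A bound for arbitrary compact subsets of $\EL$ would therefore need a
further idea.
\end{remark}

\subsection{Surface bundles}

In this subsection $\Sigma$ is closed of genus $g\geq2$. Consider an extension
$$1\to\pi_1(\Sigma)\to\Gamma\to G\to1$$
in which $\Gamma$ is hyperbolic. After passing to a subgroup of index at most two,
the monodromy of $G$ preserves orientation. Farb and Mosher
\cite[Theorem 1.2]{FM} proved that the monodromy $G\to MCG(\Sigma)$ then has finite
kernel and convex cocompact image.

\begin{cor}\label{bundles}
A hyperbolic group with a normal subgroup isomorphic to $\pi_1(\Sigma)$ has
asymptotic dimension at most $3g-1$. In particular, a closed negatively curved
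manifold that is a fiber bundle with fiber $\Sigma$ has dimension at most $3g-1$.
\end{cor}

\begin{proof}
The quotient $G$ is quasi-isometric to a convex cocompact subgroup, so
$\asdim G\leq3g-3$. By the extension theorem of Bell and Dranishnikov \cite{BD},
$\asdim\Gamma\leq\asdim G+2$.

For the second statement, note that $\pi_1(\Sigma)$ has trivial center. Hence it
injects into the fundamental group of the total space, as a normal subgroup. The
fundamental group of a closed negatively curved $m$-manifold has boundary $S^{m-1}$,
so its asymptotic dimension is $m$ by \cite{BL}.
\end{proof}

A {\it Kodaira fibration} is a holomorphic submersion $X\to C$ from a compact
complex surface to a curve, with connected fibers of genus $g\geq 2$, whose
classifying map $C\to\M_g$ is not constant. The genus of $C$ is then at least $2$.

\begin{cor}\label{kodaira}
Let $X_t\to C_t$ be a holomorphic family of Kodaira fibrations, parametrized by a
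disk. If $\pi_1(X_0)$ is hyperbolic, then the image of $C_t$ in $\M_g$ does not
depend on $t$.
\end{cor}

\begin{proof}
The group $\pi_1(C_0)$ is torsion-free, so by the theorem of Farb and Mosher the
monodromy maps it isomorphically onto a convex cocompact subgroup $H$. Since the
disk is contractible, the classifying maps lift to a continuous family of
nonconstant holomorphic maps $f_t:C_t\to\T/H$. Each $f_t(C_t)$ is a compact
irreducible curve, so it lies in the exceptional set $E$.

As $H$ is a surface group, $H^4(H;\R)=0$, and Lemma \ref{exceptional}(ii) shows
that $\dim_\C E=1$. Thus $f_t(C_t)$ is one of the finitely many irreducible
components of $E$. It varies continuously with $t$, so it is constant.
\end{proof}

\begin{appendices}
\section{Morse theory on strongly pseudoconvex manifolds}

\begin{proof}[Proof of Proposition \ref{morse}]
Let $\pi:N\to N'$ and $P$ be as in Theorem \ref{grauert}. By the embedding theorem
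for Stein spaces \cite{Nar1}, there is a proper injective holomorphic map
$N'\to\C^m$ that is an immersion at smooth points. Let $z:N\to\C^m$ be its
composition with $\pi$, and regard $P$ as a subset of $\C^m$. Then $z$ is proper,
$z^{-1}(P)=E$, and $z$ is an immersion on $N-E$. Define
$$\phi=(1+|z|^2)\prod_{a\in P}|z-a|^2 .$$
This is a smooth exhaustion function on $N$ whose zero set is $E$. On $N-E$ we have
$$\log\phi=\log(1+|z|^2)+\sum_{a\in P}\log|z-a|^2 .$$
The first term is strictly plurisubharmonic and the others are plurisubharmonic. So
$\log\phi$, and hence $\phi$, is strictly plurisubharmonic on $N-E$.

Triangulate $N$ so that $E$ is a subcomplex, and let $W$ be an open neighborhood of
$E$ that deformation retracts to $E$. Choose a regular value $\epsilon>0$ of $\phi$
so small that $N_\epsilon=\{\phi\leq\epsilon\}$ is contained in $W$. If $E$ is empty,
take $W$ and $N_\epsilon$ to be empty.

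Perturb $\phi$ slightly on $N-N_\epsilon$ so that it is a Morse function there and
remains a strictly plurisubharmonic exhaustion. At a critical point let $q$ be the
real Hessian and $J$ the complex structure. Strict plurisubharmonicity says that
$q(w)+q(Jw)>0$ for every nonzero tangent vector $w$. If $q$ is negative definite on
a subspace $R$, it follows that $R\cap JR=0$, and so $\dim_\R R\leq n$. Thus every
critical point outside $N_\epsilon$ has index at most $n$.

By Morse theory \cite{Mil}, $N$ is obtained from $N_\epsilon$, up to homotopy, by
attaching cells of dimension at most $n$. Hence $H^j(N,N_\epsilon;V)=0$ for $j>n$,
and in these degrees the restriction
$$H^j(N;V)\to H^j(N_\epsilon;V)$$
is injective. This restriction factors through $H^j(W;V)\cong H^j(E;V)$, which is
zero for $j>2\dim_\C E$.
\end{proof}
\end{appendices}

\end{document}
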